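\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Th}{Theorem}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Th]{Remark}
\newcommand{\ptp}{\widehat{\otimes}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\Co}{\mathcal Co}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Polynomial Grothendieck properties\\ without the approximation property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gonz\'alez and Guti\'errez proved that, for $k>1$, all $k$-homogeneous polynomials from a Banach space $E$ into $c_0$ are weakly compact exactly when $\cP(^kE)$ is reflexive. Under the compact approximation property, this means that $E$ is reflexive and all members of $\cP(^kE)$ are weakly continuous on bounded sets. We show that this last description is false in general, and that one space refutes it in all degrees: there is a separable space $E$ whose projective tensor powers are all reflexive, and which carries, for each $k>1$, a $k$-homogeneous polynomial that is not weakly sequentially continuous. In particular, the approximation hypothesis cannot be removed from Holub's theorem on reflexive spaces of operators. We also construct an infinite dimensional Banach space $Y$ such that $\cL(Y,Y)$ is reflexive.
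\end{abstract}

All Banach spaces below are real; the complex case is covered in Remark~\ref{complex}. The closed unit ball of $E$ is $B_E$, and $\cL(E,F)$ and $\Co(E,F)$ are the spaces of bounded and of compact operators. We write $E\ptp F$ for the projective tensor product, $\ptp^kE$ for the $k$-fold one, and $\widehat\Delta^kE$ for its symmetric part. The dual of $\widehat\Delta^kE$ is the space $\cP(^kE)$ of continuous scalar $k$-homogeneous polynomials. In the space $\cP(^kE,F)$ of $F$-valued ones we distinguish:

(a) $\cP_{wco}(^kE,F)$, the weakly compact polynomials;

(b) $\cP_{cc}(^kE,F)$, those which are weak-to-norm sequentially continuous;

(c) $\cP_{wb}(^kE,F)$, those which are weak-to-norm continuous on bounded sets; they belong to the previous class.

A space is {\it Grothendieck\/} if all its operators into $c_0$ are weakly compact. It has the {\it compact approximation property\/} (CAP) if its identity can be approximated by compact operators, uniformly on compact sets.

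Fix $k>1$ and consider the following conditions:

(I) $\cP(^kE,c_0)=\cP_{wco}(^kE,c_0)$, that is, $\widehat\Delta^kE$ is Grothendieck;

(II) $\cP(^kE)$ is reflexive;

(III) $E$ is reflexive and $\cP(^kE)=\cP_{wb}(^kE)$.

\noindent The main theorem of Gonz\'alez and Guti\'errez \cite[Theorem~5]{GG} is that (I) and (II) are equivalent. Condition (III) always implies them. The converse is known under the approximation property \cite{Ry,Al}, and under the CAP \cite{Mu}.

There is a parallel picture for operators. If $E$ and $F$ are reflexive and one of them has the approximation property, then $\cL(E,F)$ is reflexive if and only if $\cL(E,F)=\Co(E,F)$ (Ruckle \cite{Ru}, Holub \cite{Ho}). Holub suggested that the approximation hypothesis might be superfluous. Likewise, if $E\ptp F$ is Grothendieck and $F^*$ is reflexive with the bounded CAP, then $\cL(E,F^*)=\Co(E,F^*)$ \cite[Proposition~9]{GG}. See \cite{GK} for a survey.

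In this paper we show that none of these results survives without its approximation hypothesis. Our main result, Theorem~\ref{main}, gives a single space which satisfies (I) and (II) for every $k$ and fails (III) for every $k>1$. Thus the reflexivity of $\cP(^kE)$ in the theorem of \cite{GG} cannot be replaced by weak continuity, even if (I) is assumed in all degrees. We know of no earlier example, in any degree, nor of an earlier reflexive space $\cL(E,F)$ containing a noncompact operator.

We then prove that $\cL(Y,Y)$ can be reflexive with $Y$ infinite dimensional (Theorem~\ref{algebra}). Here the closest work is that of Wang and Zhu \cite{WZ}, who recently constructed a reflexive space in which every operator from a subspace into the whole space is a multiple of the inclusion plus a compact operator. We need a space with their property which also has a subspace failing the CAP, and we construct one in \S3. That section is independent of the first two.

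\subsection*{\S 1}

In this part we enlarge a space carrying a bilinear form, in such a way that the form extends and the tensor powers of the old unit ball become relatively weakly compact. The idea of improving a tensor product by repeated enlargements comes from Pisier \cite{Pi}. The comparison of averaged traces by means of random signs is that of Enflo \cite{En} and Davie \cite{Da}.

In \S1 and \S2, limits in the index $n$ (or $n_l$) are taken along a fixed free ultrafilter $\cU$. For a bounded sequence $\xi=(\xi_n)$ in a Banach space $X$, and a continuous seminorm $p$, put
$$
\Lambda_N(\xi;p)=\lim_{n_1}\cdots\lim_{n_N}\ \max_{\pm}\ p\Big(\sum_{l=1}^N\pm\xi_{n_l}\Big).
$$
We omit $p$ when it is the norm. This quantity is a seminorm in $\xi$ and is subadditive in $N$. Hence
$$
\rho(\xi):=\lim_N\Lambda_N(\xi)/N=\inf_N\Lambda_N(\xi)/N
$$
is a seminorm, and $\rho(\xi)\le\lim_n\|\xi_n\|$. We call $\xi$ {\it tame\/} if $\rho(\xi_n-x)=0$ for some $x\in X$.

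\begin{Lemma}\label{tame}
{\rm (a)} The tame sequences form a $\rho$-closed linear space. They converge weakly along $\cU$, and operators preserve them.

{\rm (b)} In $X\ptp Y$ we have $\Lambda_N(\xi_n\otimes\eta_n)\le\Lambda_N(\xi)\Lambda_N(\eta)$.

{\rm (c)} Let $\xi$ be tame. If $\eta$ converges in norm along $\cU$, or if $\sup_N\Lambda_N(\eta)<\infty$, then $(\xi_n\otimes\eta_n)$ is tame.
\end{Lemma}

\begin{proof}
(a) On constant sequences $\rho$ is the norm. So if $\rho(\xi-\xi^m)\to0$ and $\rho(\xi^m-x^m)=0$, then $(x^m)$ converges to some $x$, and $\rho(\xi-x)=0$. Weak convergence follows from the inequality $\lim_n|\phi(\xi_n)|\le\|\phi\|\rho(\xi)$, for $\phi\in X^*$. The rest is clear.

(b) As in \cite{Pe}, the tensor $\sum_l\theta_l\,\xi_{n_l}\otimes\eta_{n_l}$ is the mean, over all signs $\eps_l$, of $(\sum_l\theta_l\eps_l\xi_{n_l})\otimes(\sum_l\eps_l\eta_{n_l})$.

(c) The first case follows from (a). In the second, choose $x$ with $\rho(\xi_n-x)=0$. Then $\rho((\xi_n-x)\otimes\eta_n)=0$ by (b), and $\rho(x\otimes\eta_n)=\|x\|\rho(\eta)=0$.
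\end{proof}

An operator $J:F\to X$ will be called {\it polynomially tame\/} if $(Jx_n^1\otimes\cdots\otimes Jx_n^k)$ is tame in $\ptp^kX$ for all $k$ and all bounded sequences $(x_n^i)_n$ in $F$.

Let $\omega$ be a bounded alternating bilinear form on $F$, and put
$$
|x|=\sup\{|\omega(x,y)|:y\in B_F\}.
$$
An integer $N$ is {\it $\eps$-good\/} for $\omega$ if, for every sequence $(x_n)\subset B_F$, there is $x\in F$ with
$$
\|x\|\le N^\eps\qquad\mbox{and}\qquad\Lambda_N(x_n-x;|\cdot|)\le N^\eps .
$$
We say that $\omega$ is {\it thin\/} if, for each $\eps>0$, there are arbitrarily large $\eps$-good integers.

We need an auxiliary space. Let $\Gamma_0=\{e_0\}$ and $\Gamma_t$ ($t\ge4$) be disjoint sets, with $\Gamma_t$ of cardinality $2^t$. We call them {\it blocks}. Let $H$ be the vector space having their union as a basis, with the usual norms $\|\cdot\|_1$ and $\|\cdot\|_\infty$. Give $H$ the symmetric bilinear form for which this basis is orthogonal and $\langle e,e\rangle=(-1)^t$ for $e\in\Gamma_t$. Let $S_t$ be the set of all vectors $2^{-t/2}\sum_{e\in\Gamma_t}\pm e$.

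\begin{Lemma}\label{random}
There are $t_0\ge4$ and, for each $t\ge t_0$, two finite families $\cR_t^0$, $\cR_t^1$ of pairs $(g,g')\in S_t\times S_{t+1}$ such that:

{\rm (i)} the mean of $(g+g')\otimes(g+g')$ over either family differs from
$$
2^{-t}\sum_{e\in\Gamma_t}e\otimes e+2^{-t-1}\sum_{e\in\Gamma_{t+1}}e\otimes e
$$
by a matrix whose entries have absolute sum at most $t^{-2}$;

{\rm (ii)} if $g,\tilde g\in S_t$ are entries of two different pairs among all those chosen, then $|\langle g,\tilde g\rangle|\le t^{-2}$.
\end{Lemma}

\begin{proof}
Take $16^t$ pairs in each family, choosing all vectors independently and uniformly. In (i) the diagonal entries are exact. There are at most $9\cdot4^t$ other entries, and each is a mean of $16^t$ independent centred variables bounded by $2^{-t}$. Their absolute sum therefore has expectation at most $9\cdot2^{-t}$, and (i) fails at $t$ with probability at most $18t^22^{-t}$. By Hoeffding's inequality, (ii) fails at $t$ with probability at most $2(4\cdot16^t)^2\exp(-2^{t-1}t^{-4})$. For $t_0$ large, the sum of these bounds over $t\ge t_0$ is less than $1$.
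\end{proof}

From now on we discard the blocks $\Gamma_t$ with $4\le t<t_0$. If $V$ is an absolutely convex absorbing set in a vector space, the Banach space {\it generated\/} by $V$ is obtained from the gauge of $V$ by dividing out its kernel and completing. The image of $V$ is dense in its unit ball.

\begin{Prop}\label{step}
Let $\omega\ne0$ be a thin form on a separable space $F$. Then there are a separable space $F'$, a thin form $\omega'$ on $F'$ and a polynomially tame operator $J:F\to F'$ such that $\omega'(Jx,Jy)=\omega(x,y)$ for all $x,y\in F$.
\end{Prop}

\begin{proof}
We abbreviate the element $x\otimes h$ of the algebraic tensor product $F\otimes H$ to $xh$, and define an alternating form on $F\otimes H$ by
$$
\omega'(xh,yh')=\omega(x,y)\langle h,h'\rangle .
$$
The letter $C$ denotes constants depending only on $\omega$ and on two fixed vectors $b,c\in F$ with $\omega(b,c)=1$.

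\medskip
{\it Step 1. The space $F'$.}
Let $(y_t,z_t)_{t\ge t_0}$ be a sequence in $B_F\times B_F$ all of whose tails are dense. Let $(v_j)_{j\ge1}$ list the vectors $e_0+g$, with $g\in S_t$ and $t$ odd, each of them infinitely often. Note that
$$
\langle v_j,v_j\rangle=0,\qquad|\langle v_i,v_j\rangle|\le2 .
$$
Put $N_0=2$ and choose in turn $M_1<N_1<M_2<N_2<\cdots$, with $M_j$ and $N_j$ both $(1/j)$-good for $\omega$, so that
$$
M_j\ge N_{j-1}^{\,j},\qquad M_j\ge\|v_j\|_1,\qquad N_j\ge M_j^{\,j}.
$$
The scales $N_j$ will make $J$ polynomially tame, and the scales $M_j$ will keep $\omega'$ thin. The following elements of $F\otimes H$ are called {\it atoms\/}:

\smallskip
(A1) $xe$, where $x\in B_F$ and $e\in\Gamma_t$ ($t=0$ is allowed);

(A2) $t\,x(g+g')$, where $x\in B_F$ and $(g,g')\in\cR_t^0$;

(A3) $t\,(y_tg+\omega(y_t,z_t)\,bg')$ and $t\,(z_tg+cg')$, where $(g,g')\in\cR_t^1$;

(A4) $Zv_j$, where $Z\in F$, $\|Z\|\le N_j^2$ and $|Z|\le M_j^{-3}$.
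\smallskip

\noindent Atoms of the first three kinds are {\it ordinary}, of {\it level\/} $t$. Those of the fourth kind have {\it index\/} $j$. Since $t2^{-t/2}\le1$, an ordinary atom has the form $\sum_ea_ee$ with $\|a_e\|\le C$.

We check that $\omega'$ is bounded on pairs of atoms. For two ordinary atoms, one of which is of kind (A1), this follows from the bound on the coefficients $a_e$. Now take two atoms of kinds (A2) or (A3), with levels $t$ and $t'$. If they come from different pairs $(g,g')$, they share at most two blocks $\Gamma_s$, and $s\ge t,t'$. By Lemma~\ref{random}(ii), each common block contributes at most $Ctt's^{-2}\le C$. If they come from the same pair, then $\omega'$ vanishes on them, because $\langle g,g\rangle=-\langle g',g'\rangle$, $\omega(b,c)=1$ and $\omega$ is alternating. The same computation shows that
\begin{equation}\label{ord}
|\omega'(xh,a)|\le C|x|\qquad(x\in F,\ a\mbox{ ordinary}),
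\end{equation}
whenever $h$ is a basis vector or $h=t(g+g')$ with $(g,g')\in\cR_t^0$.

Next let $Zv_j$ be an atom of index $j$. Its pairing with an ordinary atom is at most $C|Z|\|v_j\|_1\le CM_j^{-2}$. Its pairing with an atom of index $j$ is zero. Finally, atoms of indices $i<i'$ have pairing at most $2N_i^2M_{i'}^{-3}\le2/M_{i'}$. Therefore
\begin{equation}\label{small}
|\omega'(Zv_j,a)|\le C/M_j\qquad\mbox{for every atom }a.
\end{equation}

Let $V$ be the absolutely convex hull of the atoms, and $F'$ the Banach space generated by $V$. By (A1) we have $\|xh\|\le\|x\|\|h\|_1$, so $F'$ is separable. The form $\omega'$ induces a bounded form on $F'$, with associated seminorm $|u|'=\sup\{|\omega'(u,a)|:a\mbox{ an atom}\}$. The operator $Jx=xe_0$ satisfies $\omega'(Jx,Jy)=\omega(x,y)$.

\medskip
{\it Step 2. Averages over a block.}
For $x,y\in F$ define
$$
\beta_t(x,y)=2^{-t}\sum_{e\in\Gamma_t}xe\otimes ye\ \in F'\ptp F'.
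$$
If $x,y\in B_F$ and $(g,g')\in\cR_t^0$, then $x(g+g')\otimes y(g+g')$ has norm at most $t^{-2}$, by (A2). Averaging and using Lemma~\ref{random}(i), we get
$$
\|\beta_t(x,y)+\beta_{t+1}(x,y)\|\le2t^{-2}.
$$
Hence $(-1)^t\beta_t$ converges, uniformly on $B_F\times B_F$, to a bounded bilinear map $\Theta$. Averaging in the same way the tensor product of the two atoms (A3), we get
$$
\|\beta_t(y_t,z_t)+\omega(y_t,z_t)\beta_{t+1}(b,c)\|\le Ct^{-2}.
$$
Thus $\Theta(y_t,z_t)-\omega(y_t,z_t)\tau\to0$, where $\tau=\Theta(b,c)$. By density,
\begin{equation}\label{theta}
\Theta(x,y)=\omega(x,y)\,\tau\qquad(x,y\in F).
\end{equation}

For $r\ge1$, let $\gamma_t(x^1,\dots,x^r)$ be the mean of $x^1g\otimes\cdots\otimes x^rg$ over $g\in S_t$. We claim that, as $t\to\infty$ through the odd integers, $\gamma_t$ converges uniformly on $B_F^r$ to a bounded multilinear map $\gamma$ with finite dimensional range.

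This is the usual computation of Gaussian moments. We have
$$
\gamma_t(x^1,\dots,x^r)=2^{-tr/2}\sum x^1e^1\otimes\cdots\otimes x^re^r,
$$
summed over the tuples in $\Gamma_t^r$ in which each element occurs an even number of times. For odd $r$ this is zero. For even $r$, compare it with the sum, over all partitions of $\{1,\dots,r\}$ into pairs $\{i,i'\}$, of the tensor product of the $\beta_t(x^i,x^{i'})$, each placed in positions $i,i'$. Tuples with $r/2$ distinct elements are counted once in both sums. There are $O(2^{t(r/2-1)})$ other tuples, each counted a bounded number of times. So the difference has norm $O(2^{-t})$, and the claim follows from (\ref{theta}).

\medskip
{\it Step 3. $J$ is polynomially tame.}
Let $(x_n^i)_n\subset B_F$ for $1\le i\le k$, and fix $v=e_0+g$ with $g\in S_t$, $t$ odd. We first show that $(x_n^1v\otimes\cdots\otimes x_n^kv)$ is tame.

Take $j$ with $v_j=v$, and put $N=N_j$. Choose $x^i\in F$ such that $\|x^i\|$ and $\Lambda_N(x_n^i-x^i;|\cdot|)$ are at most $N^{1/j}$. A vector $Z=\sum_{l\le N}\pm(x^i_{n_l}-x^i)$ has norm at most $2N^2$, so (A4) gives $\|Zv\|\le\max\{2,M_j^3|Z|\}$. Hence
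$$
\Lambda_N\big((x_n^i-x^i)v\big)\le M_j^3N^{1/j}\le N^{4/j},\qquad\|x^iv\|\le M_jN^{1/j}\le N^{4/j}.
$$
Expand the product, writing $x_n^iv=x^iv+(x_n^i-x^i)v$. By Lemma~\ref{tame}(b),
$$
\rho\big(x_n^1v\otimes\cdots\otimes x_n^kv-x^1v\otimes\cdots\otimes x^kv\big)\le2^kN_j^{4k/j-1}.
$$
Since $j$ can be taken arbitrarily large, our sequence is tame, by Lemma~\ref{tame}(a).

Now write $x_n^iv=Jx_n^i+x_n^ig$, expand, average over $g\in S_t$, and let $t\to\infty$. By Step 2 the convergence is uniform in $n$. So the sequence
$$
\sum_{S\subseteq\{1,\dots,k\}}\Big(\bigotimes_{i\notin S}Jx_n^i\Big)\otimes\gamma\big((x_n^i)_{i\in S}\big)
$$
is tame, where the factors are put in their original positions and empty factors are omitted. For $S\ne\emptyset$ the last factor is a bounded sequence in a finite dimensional space, so it converges in norm along $\cU$. By induction on $k$ and Lemma~\ref{tame}(c), all terms with $S\ne\emptyset$ are tame. Hence so is the remaining term, $Jx_n^1\otimes\cdots\otimes Jx_n^k$.

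\medskip
{\it Step 4. $\omega'$ is thin.}
Fix $j\ge2$, and put $M=M_j$ and $L=N_{j-1}\le M^{1/j}$. Let $h$ be a vector as in (\ref{ord}), or one of $v_1,\dots,v_{j-1}$. In both cases $\|h\|_\infty\le1$. For $x\in F$ we have
\begin{equation}\label{head}
\|xh\|\le L\|x\|,\qquad|xh|'\le C\big(L^3|x|+M^{-2}\|x\|\big).
\end{equation}
Indeed, $\|v_i\|_1\le L$ for $i<j$. This gives the first inequality and, together with (\ref{ord}), bounds the pairing of $xh$ with an ordinary atom by $CL|x|$. The pairing with an atom $Zv_i$ is at most $|\omega(x,Z)|\|v_i\|_1$. This is at most $L^3|x|$ if $i<j$, and at most $M^{-2}\|x\|$ if $i\ge j$.

Let $(u_n)\subset B_{F'}$. After a norm null perturbation, each $u_n$ is an absolutely convex combination of atoms. Let $\lambda_{n,t}$ be the sum of the absolute values of the coefficients of the ordinary atoms of level $t$ in this combination, and let $\lambda_t=\lim_n\lambda_{n,t}$. Choose $t_1$ with $\sum_{t>t_1}\lambda_t\le1/M$. We split $u_n=p_n+q_n+r_n+s_n$ as follows.

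The part $p_n$ collects the atoms (A1) and (A2) of level at most $t_1$, and the atoms of index less than $j$. Thus $p_n=\sum_hx_{n,h}h$, where $h$ runs over a fixed finite set of vectors satisfying (\ref{head}), and $\sum_h\|x_{n,h}\|\le L^2$. Put $\mu_h=\lim_n\|x_{n,h}\|$. Since $M$ is $(1/j)$-good, there is $x_h\in F$ such that $\|x_h\|$ and $\Lambda_M(x_{n,h}-x_h;|\cdot|)$ are at most $\mu_hM^{1/j}$. Trivially, $\Lambda_M(x_{n,h}-x_h)\le2M^2\mu_h$. By (\ref{head}), the vector $p=\sum_hx_hh$ satisfies
$$
\|p\|\le L^3M^{1/j},\qquad\Lambda_M(p_n-p;|\cdot|')\le CL^5M^{1/j}.
$$

The part $q_n$ collects the atoms (A3) of level at most $t_1$. These are finite in number, so $q_n$ converges in norm to some $q\in B_{F'}$.

The part $r_n$ collects the atoms of index at least $j$. By (\ref{small}), $\Lambda_M(r_n;|\cdot|')\le C$.

The part $s_n$ collects the ordinary atoms of level greater than $t_1$. Suppose $n_1,\dots,n_{l-1}$ are given, and let $t'$ exceed $t_1$ and all levels occurring in $s_{n_1},\dots,s_{n_{l-1}}$. For $n_l$ in a set belonging to $\cU$, the atoms of $s_{n_l}$ with level at most $t'$ have total absolute coefficient at most $2/M$. Removing them, for $l=1,\dots,M$, changes $\sum_l\pm s_{n_l}$ by at most $2$ in norm. The $M$ remaining vectors involve pairwise disjoint sets of blocks. An atom involves at most two blocks, so it has nonzero pairing with at most two of these vectors. Therefore $\Lambda_M(s_n;|\cdot|')\le C$.

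Altogether, $u=p+q$ satisfies $\|u\|\le2M^{4/j}$ and $\Lambda_M(u_n-u;|\cdot|')\le CM^{6/j}$. Since $M_j^{1/j}\to\infty$, the integer $M_j$ is $(7/j)$-good for $\omega'$ for all large $j$.
\end{proof}

\subsection*{\S 2}

We now iterate Proposition~\ref{step} and glue the resulting spaces by a reflexive sum, in the spirit of \cite{DFJP}. The sum is taken in the original Tsirelson space $T^*$, which was the first example of an infinite dimensional space satisfying (II) for all $k$ \cite{AAD}. Recall that $T^*$ is reflexive and has a normalized $1$-unconditional basis, and that a sum of $N$ successive finitely supported vectors of $B_{T^*}$, all supported after $N$, has norm at most $2$ (see \cite{CS}).

\begin{Prop}\label{factor}
Let $\omega\neq0$ be a thin form on a separable space $F$. Then there are a separable space $G$, an operator $I:F\to G$ and a bounded bilinear form $\omega_G$ on $G$ such that $\omega_G(Ix,Iy)=\omega(x,y)$ and $\ptp^kG$ is reflexive for every $k\ge1$.
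\end{Prop}

\begin{proof}
Starting from $F_1=F$, Proposition~\ref{step} gives separable spaces $F_d$ with thin forms, and polynomially tame operators $J_d:F_d\to F_{d+1}$ which preserve the forms. On the algebraic direct limit we have a form $\omega_G$, and canonical maps $I_d$ defined on $F_d$ with $I_d=I_{d+1}J_d$. Choose inductively $\eps_d>0$ so that
$$
\eps_d\eps_{d'}|\omega_G(I_dx,I_{d'}y)|\le2^{-d-d'}\qquad(x\in B_{F_d},\ y\in B_{F_{d'}}).
$$
Let $W$ be the set of all finite sums $\sum_d\eps_dI_dx_d$ with $x_d\in F_d$ and $(\|x_d\|)_d\in B_{T^*}$. It is absolutely convex and absorbing, and $|\omega_G|\le1$ on $W\times W$. Let $G$ be the Banach space generated by $W$, and put $I=I_1$. Each $I_d:F_d\to G$ is bounded, so $G$ is separable. Moreover, $I_d=I_{d+1}J_d$ is polynomially tame.

Let $u_n=\sum_d\eps_dI_dx_{n,d}$ be a sequence in $W$. Put $\lambda_n=(\|x_{n,d}\|)_d\in B_{T^*}$, and let $\lambda$ be the weak limit of $(\lambda_n)$. Given $\delta>0$, take $D$ with $\|\lambda1_{(D,\infty)}\|\le\delta$. Let $D_n$ be the largest $m\in[D,D+n]$ with $\|(\lambda_n-\lambda)1_{[1,m]}\|\le1/m$, or $D_n=D$ if there is none. Then $\lim_nD_n=\infty$. Let $h_n$ and $w_n$ be the parts of $u_n$ with $d\le D$ and $d>D_n$, respectively. Both lie in $W$, and
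$$
\lim_n\|u_n-h_n-w_n\|\le\delta .
$$
The sequence $(h_n)$ is the image under $I_D$ of a bounded sequence. By the property of $T^*$ recalled above, $\Lambda_N(w_n)\le2$ for all $N$.

Do this for $k$ sequences $(u_n^i)_n$ in $W$, with a common $D$, and expand $\bigotimes_i(h_n^i+w_n^i)$. Any product of the $h_n^i$ is tame. Any product of the $w_n^i$ has $\Lambda_N\le2^k$ for all $N$, by Lemma~\ref{tame}(b). So every term of the expansion is tame, by Lemma~\ref{tame}(c). Letting $\delta\to0$, we conclude that $(u_n^1\otimes\cdots\otimes u_n^k)$ is tame, and in particular has a weak cluster point.

By Eberlein's theorem, the set $\{u^1\otimes\cdots\otimes u^k:u^i\in W\}$ is relatively weakly compact. Its closed convex hull is the unit ball of $\ptp^kG$, which is then weakly compact by Krein's theorem.
\end{proof}

\begin{Th}\label{main}
There is a separable reflexive Banach space $E$ such that:

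{\rm (a)} for every $k$, the spaces $\ptp^kE$ and $\cP(^kE)$ are reflexive, and $\cP(^kE,c_0)=\cP_{wco}(^kE,c_0)$;

{\rm (b)} for every $k>1$, we have $\cP(^kE)\ne\cP_{cc}(^kE)$, and so $\cP(^kE)\ne\cP_{wb}(^kE)$;

{\rm (c)} $\cL(E,E^*)\ne\Co(E,E^*)$.
\end{Th}

\begin{proof}
On $\ell_1$, with unit vectors $\delta_m$, consider the form
$$
\omega(x,y)=\sum_m(x_{2m-1}y_{2m}-x_{2m}y_{2m-1}).
$$
Here $|x|=\|x\|_\infty$. If $(x^n)\subset B_{\ell_1}$ has coordinatewise limit $x$, then $\|x\|\le1$, and $\lim_n\|u\pm(x^n-x)\|_\infty\le\max\{\|u\|_\infty,2\}$ for each $u\in c_0$. Thus $\Lambda_N(x^n-x;|\cdot|)\le2$ for all $N$, and $\omega$ is thin.

Take $G$ from Proposition~\ref{factor}, and let $E=G\oplus G$. Then $\ptp^kE$ is isomorphic to a sum of $2^k$ copies of $\ptp^kG$, so it is reflexive. Hence $\widehat\Delta^kE$ is reflexive. Every $k$-homogeneous polynomial on $E$ factors linearly through this space, and (a) follows.

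Define $Q\in\cP(^2E)$ by $Q(x,y)=\omega_G(x,y)$, and let $A$ be the associated symmetric bilinear form. The bounded sequence $z_m=(I\delta_{2m-1},I\delta_{2m})$ satisfies $A(z_m,z_m)=1$ and $A(z_m,z_{m'})=0$ for $m\ne m'$. So the operator $E\to E^*$ defined by $A$ is not compact, which is (c).

Passing to a subsequence, assume that $(z_m)$ converges weakly. Then $w_m=z_{2m}-z_{2m+1}$ is weakly null, and $Q(w_m)=2$. Choose $z\in E$ and $\phi\in E^*$ with $\phi(z)=1$, and put $P=Q\,\phi^{k-2}$. Then $P(z+w_m)\to P(z)+2$, which proves (b).
\end{proof}

\begin{Cor}
There is a separable reflexive space $E$ such that $\cL(E,E^*)$ is reflexive and $E\ptp E$ is Grothendieck, although some operator $E\to E^*$ is not compact. Consequently, the approximation hypotheses in {\rm \cite{Ho}} and in {\rm \cite[Proposition~9]{GG}} cannot be omitted.
\end{Cor}

\subsection*{\S 3}

In this part we show that the noncompact operator in a reflexive space of operators can be the identity. We construct a reflexive space $X$ which has the operator property obtained by Wang and Zhu \cite{WZ}, and has no cotype less than $3$.

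As in \cite{WZ}, the norm is a sum of powers of seminorms, and we use the coding of Gowers and Maurey \cite{GM} and the separation argument of Argyros and Haydon \cite{AH}. Our seminorms are different: they allow plain averages in place of the selection of coefficients made in \cite{WZ}. The link imposed below between weights and supports is a form of the saturation under constraints used in \cite{AM}. Limits are now ordinary limits.

Put $n_0=10$ and, for $j\ge1$,
$$
m_j=n_{j-1}^4,\qquad n_j=m_j^{\,n_{j-1}},\qquad\frac1{p_j}=\frac13+\frac1{n_{j-1}}.
$$
Then $n_j^{1/p_j-1/3}=m_j$, and $N^{1/p_j-1/3}\le2$ for $N\le n_{j-1}$. Also $\sum_jm_j^{-1/2}\le1/50$, and $n_{j+1}\ge n_j^{40}$.

For an interval $I$ of positive integers, $Ix$ denotes the restriction of $x\in c_{00}$ to $I$. Consider the families $(a_j)_{j\ge1}$ of seminorms on $c_{00}$ such that $a_j(x)$ depends only on the coordinates after $j$, and
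$$
a_j(Ix)\le a_j(x)\le2\|x\|_1/m_j\qquad\mbox{for all intervals }I.
$$
For such a family put
$$
\|x\|_I=\Big(\sum_{j\in I}\big(|x(j)|^6+a_j(Ix)^6\big)\Big)^{1/6},\qquad\|x\|=\|x\|_{\mathbb N}.
$$
Note that $\|x\|_I\le2\|Ix\|_1$, that $\|x\|_I$ increases with $I$, and that restricting $x$ to an interval does not increase $\|x\|_I$.

Consider the tuples $(j,s_0,f_1,s_1,\dots,f_l,s_l)$, $l\ge0$, where $j$ and the $s_i$ are positive integers and the $f_i$ are finitely supported rational functionals. Fix an injection $\sigma$ from this countable set into the even integers, whose value at each tuple exceeds its last entry. A sequence $(s_0,f_1,s_1,\dots,f_d,s_d)$ is {\it $j$-special\/} if $s_0\ge j$, $d\le n_j$ and, for each $l\le d$:

(a) the {\it weight\/} $j_l=\sigma(j,s_0,\dots,f_{l-1},s_{l-1})$ lies in $I_l=(s_{l-1},s_l]$;

(b) $f_l$ is supported in $I_l$, and $|f_l|\le a_{j_l}$ on $c_{00}$.

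\noindent We require that
\begin{align*}
a_j(x)&=\frac1{m_j}\sup\Big(\sum_{l\le d}\|x\|_{I_l}^{p_j}\Big)^{1/p_j}&&(j\mbox{ even}),\\
a_j(x)&=\frac1{m_j}\sup\Big(\sum_{l\le d}|f_l(Jx)|^{p_j}\Big)^{1/p_j}&&(j\mbox{ odd}).
\end{align*}
The first supremum is over intervals $j<I_1<\cdots<I_d$ with $d\le n_j$. The second is over $j$-special sequences and intervals $J$. In both cases, $m_ja_j(x)$ is a supremum of $\ell_{p_j}$-norms of families $(\pi_l(x))_{l\le d}$, where the $\pi_l$ are seminorms with $\pi_l\le\|\cdot\|_{I_l}$ and $j<I_1<\cdots<I_d$. We call such a family a {\it test}.

The admissible families $(a_j)$ are closed under pointwise suprema, so they form a complete lattice. The right hand sides above define an order preserving map of this lattice into itself. By the Knaster--Tarski theorem it has a fixed point. We choose one, and let $X$ be the completion of $(c_{00},\|\cdot\|)$. The unit vectors form a bimonotone basis of $X$.

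We record two inequalities. If $j$ is even and $j<I_1<\cdots<I_{n_j}$, then
\begin{equation}\label{low}
a_j(x)\ge n_j^{1/3}\min_l\|x\|_{I_l}.
\end{equation}
If $x$ is supported after $r$, then at most one interval of a test meets both $[1,r]$ and the support of $x$. Applying H\"older's inequality to the other intervals, we get, for every $j$,
\begin{equation}\label{up}
a_j(x)\le\frac{\|x\|}{m_j}+\sup\Big\{\Big(\sum_{l\le d}\|x\|_{I_l}^3\Big)^{1/3}:r<I_1<\cdots<I_d,\ d\le n_j\Big\}.
\end{equation}

\begin{Lemma}\label{av}
Let $N=n_h$ and $h\le r_0<r_1<\cdots<r_N$. Suppose $x_i\in B_X$ is supported in $J_i=(r_{i-1},r_i]$, and $\sum_{r_0<j\le r_{i-1}}a_j(x_i)^6\le N^{-6}$. Then $u=N^{-1/3}\sum_{i\le N}\pm x_i$ satisfies:

{\rm (a)} $\|u\|_{(r_0,\infty)}\le2N^{-1/6}$;

{\rm (b)} $a_j(u)\le\|u\|/m_j+4(n_j/N)^{1/6}$ for $j\le h$;

{\rm (c)} $a_j(u)\le2\max_ia_j(x_i)+m_j^{-1/2}$ for $j>h$.
\end{Lemma}

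\begin{proof}
Suppose an interval $I>r_0$ meets $\kappa$ of the $J_i$. For each such $i$, consider the family $(|x_i(j)|,a_j(x_i))_{j>r_0}$. Its part with $j\in J_i$ has $\ell_6$-norm at most $1$, and these parts are disjoint. Its part with $j\le r_{i-1}$ has norm at most $1/N$, and the rest is zero. Hence
$$
\|u\|_I\le N^{-1/3}(\kappa^{1/6}+\kappa/N)\le2N^{-1/3}\kappa^{1/6},
$$
which gives (a). For $d\le n_j\le N$ successive intervals, the corresponding numbers $\kappa_l$ add up to at most $2N$, so $\sum_l\kappa_l^{1/2}\le(2Nn_j)^{1/2}$. Now (\ref{up}) gives (b).

In a test for $a_j$, at most $N$ intervals meet two or more of the $J_i$, and for each of them $\pi_l(\sum\pm x_i)\le N$. Grouping the other intervals according to the $J_i$ they meet, we obtain
$$
a_j\Big(\sum\pm x_i\Big)\le N^{1/p_j}\max_ia_j(x_i)+N^2/m_j .
$$
For $j>h$ we have $N^{1/p_j-1/3}\le2$ and $N^2\le m_j^{1/2}$, so (c) follows.
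\end{proof}

\begin{Lemma}\label{pure}
Let $(x_i)\subset B_X$ be a block sequence such that $\alpha_j=\lim_ia_j(x_i)$ exists for each $j$. Then there are numbers $\eta_h\to0$ with the following property. For every $h$, each tail of the sequence contains $N=n_h$ terms such that, for all signs, their sum $u=N^{-1/3}\sum\pm x_i$ satisfies
$$
\|u\|\le9,\qquad a_j(u)\le10/m_j\quad(j<h),\qquad a_j(u)\le\eta_h\quad(j>h).
$$
\end{Lemma}

\begin{proof}
We have $\sum_j\alpha_j^6\le1$. Choose $r_0\ge h$ with $\sum_{j>r_0}\alpha_j^6<N^{-6}$. We can then pick $N$ terms, one after another, which satisfy the hypotheses of Lemma~\ref{av} and also $a_j(x_i)\le\alpha_j+1/m_j$ for $j\le r_0$. That lemma gives
\begin{align*}
a_j(u)&\le(\|u\|+1)/m_j\quad(j<h),&a_h(u)&\le\|u\|/m_h+4,\\
a_j(u)&\le2\alpha_j+3m_j^{-1/2}\quad(h<j\le r_0),&\|u\|_{(r_0,\infty)}&\le2N^{-1/6}.
\end{align*}
Therefore $\|u\|\le\|u\|/50+8$, and so $\|u\|\le9$. It suffices to take $\eta_h=2\sup_{j>h}\alpha_j+3n_h^{-1/6}$.
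\end{proof}

\begin{Lemma}\label{esc}
Let $(w_i)$ be a bounded block sequence such that $\nu_r=\lim_i\|w_i\|_{(r,\infty)}$ exists for each $r\ge0$. If $\lim_r\nu_r=0$, then $\|w_i\|\to0$.
\end{Lemma}

\begin{proof}
By (\ref{up}), $\limsup_ia_j(w_i)\le\nu_0/m_j+n_j\nu_r$ for all $r$, so $\limsup_ia_j(w_i)\le\nu_0/m_j$. For large $i$ we have $\|w_i\|\le\sum_{j\le r}a_j(w_i)+\|w_i\|_{(r,\infty)}$. Thus $\nu_0\le\nu_0/50+\nu_r$ for all $r$, and $\nu_0=0$.
\end{proof}

\begin{Prop}\label{refl}
The space $X$ is reflexive, and has no cotype less than $3$.
\end{Prop}

\begin{proof}
By Lemma~\ref{pure}, every normalized block sequence contains, for each $h$, $N=n_h$ terms with $\|\sum\pm x_i\|\le9N^{1/3}$ for all signs. This proves the assertion on cotype, and shows that the basis is shrinking.

If the basis were not boundedly complete, there would be a block sequence $(w_i)$ with $\|w_i\|\ge1$ and bounded partial sums. By Lemma~\ref{esc}, we could find $c>0$, a subsequence $(w_{i_l})$ and successive intervals $I_l$ containing the supports of its terms, with $\|w_{i_l}\|_{I_l}\ge c$. A partial sum $S$ which includes $w_{i_l}$ satisfies $\|S\|_{I_l}\ge c$. By (\ref{low}), the partial sums would be unbounded. So $X$ is reflexive, by James' theorem.
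\end{proof}

\begin{Prop}\label{spc}
Let $Y$ be an infinite dimensional closed subspace of $X$. Every $T\in\cL(Y,X)$ is a multiple of the inclusion plus a compact operator.
\end{Prop}

\begin{proof}
Assume $\|T\|\le1$. The main point is that every normalized weakly null sequence $(y_i)\subset Y$ has a subsequence with $Ty_i-\lambda y_i\to0$ for some scalar $\lambda$.

Passing to a subsequence, we find $x_i,z_i\in B_X$, both supported in the $i$th of a sequence of successive intervals, with $\sum_i(\|y_i-x_i\|+\|Ty_i-z_i\|)\le1$. Then
\begin{equation}\label{dom}
\Big\|\sum c_iz_i\Big\|\le\Big\|\sum c_ix_i\Big\|+\max_i|c_i|
\end{equation}
for all finitely supported scalars $(c_i)$. We may also assume that all the limits $\lim_ia_j(x_i)$ and $\nu_r(s,t)=\lim_i\|sx_i+tz_i\|_{(r,\infty)}$ exist. If $\nu_0$ vanishes at a nonzero point of $\mathbb R^2$, we are done.

Suppose it does not. By Lemma~\ref{esc}, the decreasing limit of the seminorms $\nu_r$ is a norm on $\mathbb R^2$. For fixed $r$, the convergence to $\nu_r$ is uniform on the unit circle. So, after passing to a further subsequence, there are $c>0$ and successive finite intervals $E_i$, containing the supports of $x_i$ and $z_i$, such that
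$$
\|z_i-\lambda x_i\|_{E_i}\ge c\qquad\mbox{for all }i\mbox{ and }\lambda .
$$

Fix an odd $h$, and put $N=n_h$. Choose $s_0\ge h$ so that the numbers given by Lemma~\ref{pure} for $(x_i)$ satisfy $\eta_j\le N^{-2}$ for $j>s_0$. We build an $h$-special sequence of length $N$. Given its terms up to $s_{l-1}$, let $j_l$ be the next weight. Apply Lemma~\ref{pure} with $j_l$ in place of $h$, to get a set $A_l$ of $n_{j_l}$ indices $i$ with $E_i>j_l$. Put
$$
u_l=n_{j_l}^{-1/3}\sum_{i\in A_l}x_i,\qquad v_l=n_{j_l}^{-1/3}\sum_{i\in A_l}z_i,\qquad s_l=\max\bigcup_{i\in A_l}E_i .
$$
By (\ref{low}), $a_{j_l}(v_l-\lambda u_l)\ge c$ for all $\lambda$. Also, $a_{j_l}$ is a norm on the vectors supported in $(j_l,s_l]$. The Hahn--Banach theorem and a small perturbation give a rational functional $f_l$, supported in that interval, with
$$
|f_l|\le a_{j_l},\qquad|f_l(u_l)|\le1/N,\qquad f_l(v_l)\ge c/2 .
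$$
This completes the inductive step.

Let $u=N^{-1/3}\sum_lu_l$ and $v=N^{-1/3}\sum_lv_l$. The special sequence gives $\|v\|\ge a_h(v)\ge c/2$, while (\ref{dom}) gives $\|v\|\le\|u\|+N^{-1/3}$. We reach a contradiction by showing that $\|u\|\to0$ as $h\to\infty$.

We have $a_j(u_l)\le10/m_j$ for $j\le s_{l-1}$, and $m_{h+1}=N^4$. So Lemma~\ref{av} applies to the vectors $u_l/9$, with $r_0=h$ and $r_l=s_l$ for $l\geq1$. It yields
\begin{equation}\label{last}
\|u\|\le18N^{-1/6}+\frac{\|u\|}{50}+36\sum_{j<h}\Big(\frac{n_j}{n_h}\Big)^{1/6}+a_h(u).
\end{equation}
To estimate $a_h(u)$, take an interval $J$ and an $h$-special sequence with functionals $f'_{l'}$ and weights $j'_{l'}>h$. If $j'_{l'}\ne j_l$, then
$$
|f'_{l'}(Ju_l)|\le a_{j'_{l'}}(u_l)\le\max\{10/m_{h+1},\eta_{j_l}\}\le N^{-2},
$$
and these terms add up to at most $1$. If $j'_{l'}=j_l$, the injectivity of $\sigma$ shows that $l'=l$ and that the two special sequences agree up to $s_{l-1}$. So $f'_l=f_l$ for all such $l$, except perhaps the largest. Moreover, $Ju_l$ equals $0$ or $u_l$ for all but at most two values of $l$. Thus at most three of these terms are bounded by $9$, and the others by $1/N$. Hence $a_h(u)\le29N^{-1/3}$, and (\ref{last}) shows that $\|u\|\to0$. The main point is proved.

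Suppose now that two normalized weakly null sequences $(y_i)$ and $(y_i')$ have scalars $\lambda$ and $\lambda'$. Passing to subsequences, we may assume that $y_i$ and $y_i'$ are close to successive blocks, so that $\|sy_i+ty_i'\|\ge\frac12\max\{|s|,|t|\}$. Applying the main point to $(y_i+y_i')$, normalized, we get $\mu$ with $(\lambda-\mu)y_i+(\lambda'-\mu)y_i'\to0$ along a subsequence. Hence $\lambda=\lambda'$. It follows that, for a single $\lambda$, the operator $y\mapsto Ty-\lambda y$ takes weakly null sequences to norm null ones. Since $Y$ is reflexive, this operator is compact.
\end{proof}

We use two known results. By a theorem of Szankowski \cite{Sz}, in the form given in \cite[Vol.~II, Theorem~1.g.6]{LT}, a space which fails to have cotype $q$ for some $q>2$ has a closed subspace without the CAP. By a theorem of Grothendieck \cite[Vol.~I, Proposition~1.e.3]{LT}, every linear functional on $\cL(Y,Y)$ which is continuous for uniform convergence on compact sets is given by an element of $Y\ptp Y^*$.

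\begin{Th}\label{algebra}
There is an infinite dimensional separable Banach space $Y$ such that $\cL(Y,Y)$ and $Y\ptp Y^*$ are reflexive. In particular, both are Grothendieck spaces.
\end{Th}

\begin{proof}
By Proposition~\ref{refl} and Szankowski's theorem, $X$ has a closed subspace $Y$ without the CAP. It is reflexive and infinite dimensional, and the dual of $Y\ptp Y^*$ is $\cL(Y,Y)$. By the Hahn--Banach theorem and Grothendieck's result, there is $\tau\in Y\ptp Y^*$ which vanishes on $\Co(Y,Y)$ and takes the value $1$ at the identity.

Let $(y_i)\subset B_Y$ and $(\phi_i)\subset B_{Y^*}$. Passing to a subsequence, assume that $y_i\to y$ and $\phi_i\to\phi$ weakly, and that $(\phi_i-\phi)(y_i-y)\to\theta$. By Proposition~\ref{spc}, each $T\in\cL(Y,Y)$ has the form $\lambda\,\mathrm{id}+K$ with $K$ compact. Therefore
$$
\phi_i(Ty_i)\longrightarrow\phi(Ty)+\lambda\theta=\langle y\otimes\phi+\theta\tau,\,T\rangle .
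$$
So $(y_i\otimes\phi_i)$ converges weakly in $Y\ptp Y^*$. By the theorems of Eberlein and Krein, the unit ball of $Y\ptp Y^*$ is weakly compact.
\end{proof}

\begin{Rem}\label{complex}
Theorems~\ref{main} and~\ref{algebra} also hold for complex scalars. Indeed, the complex multilinear forms on the complexification of $E$, and the complex operators on the complexification of $Y$, form the complexifications of the corresponding real spaces. Reflexivity is therefore preserved, and the polynomials and the operator in Theorem~\ref{main}(b) and (c) extend.
\end{Rem}

\begin{thebibliography}{DFJP}

\bibitem[Al]{Al} R. Alencar, On reflexivity and basis for $P(^mE)$, {\it Proc. Roy. Irish Acad.} {\bf 85A} (1985), 131--138.

\bibitem[AAD]{AAD} R. Alencar, R. M. Aron and S. Dineen, A reflexive space of holomorphic functions in infinitely many variables, {\it Proc. Amer. Math. Soc.} {\bf 90} (1984), 407--411.

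\bibitem[AH]{AH} S. A. Argyros and R. G. Haydon, A hereditarily indecomposable $\mathcal L_\infty$-space that solves the scalar-plus-compact problem, {\it Acta Math.} {\bf 206} (2011), 1--54.

\bibitem[AM]{AM} S. A. Argyros and P. Motakis, A reflexive hereditarily indecomposable space with the hereditary invariant subspace property, {\it Proc. London Math. Soc.} {\bf 108} (2014), 1381--1416.

\bibitem[CS]{CS} P. G. Casazza and T. J. Shura, {\it Tsirelson's Space}, Lecture Notes in Math. {\bf 1363}, Springer, 1989.

\bibitem[Da]{Da} A. M. Davie, The approximation problem for Banach spaces, {\it Bull. London Math. Soc.} {\bf 5} (1973), 261--266.

\bibitem[DFJP]{DFJP} W. J. Davis, T. Figiel, W. B. Johnson and A. Pe\l czy\'nski, Factoring weakly compact operators, {\it J. Funct. Anal.} {\bf 17} (1974), 311--327.

\bibitem[En]{En} P. Enflo, A counterexample to the approximation problem in Banach spaces, {\it Acta Math.} {\bf 130} (1973), 309--317.

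\bibitem[GG]{GG} M. Gonz\'alez and J. M. Guti\'errez, Polynomial Grothendieck properties, {\it Glasgow Math. J.} {\bf 37} (1995), 211--219; arXiv:math/9404214.

\bibitem[GK]{GK} M. Gonz\'alez and T. Kania, Grothendieck spaces: the landscape and perspectives, {\it Japan. J. Math.} {\bf 16} (2021), 247--313.

\bibitem[GM]{GM} W. T. Gowers and B. Maurey, The unconditional basic sequence problem, {\it J. Amer. Math. Soc.} {\bf 6} (1993), 851--874.

\bibitem[Ho]{Ho} J. R. Holub, Reflexivity of $L(E,F)$, {\it Proc. Amer. Math. Soc.} {\bf 39} (1973), 175--177.

\bibitem[LT]{LT} J. Lindenstrauss and L. Tzafriri, {\it Classical Banach Spaces I, II}, Springer, 1977, 1979.

\bibitem[Mu]{Mu} J. Mujica, Reflexive spaces of homogeneous polynomials, {\it Bull. Polish Acad. Sci. Math.} {\bf 49} (2001), 211--222.

\bibitem[Pe]{Pe} A. Pe\l czy\'nski, A property of multilinear operations, {\it Studia Math.} {\bf 16} (1957), 173--182.

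\bibitem[Pi]{Pi} G. Pisier, Counterexamples to a conjecture of Grothendieck, {\it Acta Math.} {\bf 151} (1983), 181--208.

\bibitem[Ru]{Ru} W. H. Ruckle, Reflexivity of $L(E,F)$, {\it Proc. Amer. Math. Soc.} {\bf 34} (1972), 171--174.

\bibitem[Ry]{Ry} R. A. Ryan, {\it Applications of topological tensor products to infinite dimensional holomorphy}, Ph.D. thesis, Trinity College, Dublin, 1980.

\bibitem[Sz]{Sz} A. Szankowski, Subspaces without the approximation property, {\it Israel J. Math.} {\bf 30} (1978), 123--129.

\bibitem[WZ]{WZ} P. Wang and Z. Zhu, Reflexive Banach space with scalar-plus-compact property, preprint (2026), arXiv:2612.20780.

\end{thebibliography}

\end{document}
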